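\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Lipschitz tubes and finite sets]{Covering by Lipschitz tubes and an Erd\H{o}s--Szekeres theorem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among any $n$ points in $\R^d$ there are at least $n^{k/d}$ on a $k$-dimensional Lipschitz graph whose constant depends only on $d$. Hence a set of measure $m>0$ can be covered by tubes around such graphs, with widths satisfying $\sum w_j^{d-k}=O(m^{(d-k)/d})$. This extends a planar theorem of Alberti, Cs\"ornyei and Preiss to all dimensions with the sharp exponent, and answers a question going back to Matou\v{s}ek. For $d\ge3$, the statement about hypersurfaces becomes false, for every Lipschitz constant, if only coordinate directions are allowed. By a separate argument we show that every set of positive measure in $\R^d$ can be mapped onto a ball by a $1$-Lipschitz map, which answers a question of Laczkovich.
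\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Tube null sets and Lipschitz tubes}

Let $1\le k<d$, and let $\mathcal F$ be a family of $k$-dimensional surfaces in $\R^d$. An \emph{$\mathcal F$-tube} $T$ of width $w(T)$ is the open $w(T)$-neighbourhood of a member of $\mathcal F$. A set is \emph{$\mathcal F$-tube null} if it has countable covers by $\mathcal F$-tubes with $\sum_j w(T_j)^{d-k}$ arbitrarily small.

For lines, this notion comes from the localisation problem for spherical Fourier integrals \cite{CSV07}. Shmerkin and Suomala \cite{SS15} showed that, for the family of $k$-planes, sets of dimension $d-k$ may already fail to be tube null. In the plane they also found sets of less than full dimension which are not null for tubes around algebraic curves of bounded degree, or around convex curves. They asked how large the family can be before such sets disappear.

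The other end of this scale has been understood in the plane. Alberti, Cs\"ornyei and Preiss \cite{ACP05} proved that a planar set of measure $m>0$ can be covered by tubes around $1$-Lipschitz graphs with total width $O(\sqrt m)$, and that Lebesgue null sets are null for these tubes. The theorem underlies their work on the differentiability of Lipschitz maps, and they posed its extension to higher dimensions as an open problem \cite{ACP05,ACP10}. Our first result is such an extension.

By an \emph{$L$-graph of dimension $k$} we mean a set $\{x+\varphi(x):x\in V\}$, where $V$ is a $k$-dimensional subspace and $\varphi\colon V\to V^\perp$ is $L$-Lipschitz. Let $\LL_k(L)$ be the family of these sets, and let $|A|$ denote Lebesgue outer measure.

\begin{theorem}\label{thm:tubes}
For each $d\ge2$ there are $L,C<\infty$ with the following property. If $1\le k<d$, $A\subset\R^d$ and $\eps>0$, then $A$ can be covered by countably many $\LL_k(L)$-tubes $T_j$ with
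\[
\sum_j w(T_j)^{d-k}\le C|A|^{(d-k)/d}+\eps .
\]
Moreover, $A$ is $\LL_k(L)$-tube null if and only if $|A|=0$.
\end{theorem}

Balls show that the exponent is optimal. The qualitative statement for $k=d-1$, in the form of a decomposition of null sets (see Section \ref{sec:gen}), was announced by Cs\"ornyei and Jones \cite{CJ}. A version of it for singular measures follows from the work of De Philippis and Rindler \cite{DPR16}. On the quantitative side, the closest result we know is Guth's multilinear Kakeya inequality for Lipschitz curves \cite{Guth15}, which loses a small power of the ratio between the largest and the smallest scale. The point of Theorem \ref{thm:tubes} is that nothing is lost.

\subsection{Finite sets and the choice of directions}

The planar theorem rests on the Erd\H{o}s--Szekeres lemma: among $n$ points in the plane, at least $\sqrt n$ lie on a $1$-Lipschitz graph over one of the two axes. Matou\v{s}ek \cite{Mat97} asked for an analogue in $\R^d$, with $n^{1-1/d}$ points on a Lipschitz hypersurface. The literal analogue is false; see Szab\'o and Tardos \cite{ST01}. To our knowledge the problem has remained open for large Lipschitz constants, both with fixed axes and with axes that may be rotated; see the discussion in \cite{ACP05}. We settle both versions. The positive answer is our main result, and Theorem \ref{thm:tubes} is deduced from it.

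\begin{theorem}\label{thm:points}
For each $d\ge2$ there is $L<\infty$ such that, for $1\le k<d$, every set of $n$ points in $\R^d$ has at least $n^{k/d}$ points on an $L$-graph of dimension $k$. The whole set can be covered by at most $d\,n^{1-k/d}$ such graphs.
\end{theorem}

The grid $\{1,\dots,m\}^d$ shows that both exponents are sharp. Outside the plane, the freedom to choose the direction cannot be given up.

\begin{theorem}\label{thm:coordinates}
Let $d\ge3$ and $L\ge1$. There are $c>0$ and arbitrarily large finite sets $S\subset\R^d$ such that no $L$-graph over a coordinate hyperplane contains more than $(\#S)^{1-1/d-c}$ points of $S$.
\end{theorem}

We are aware that Cs\"ornyei and Jones have unpublished examples concerning Kakeya-type estimates for Lipschitz curves. We have not seen them, and they may be related to this construction.

\subsection{Further results}

Matou\v{s}ek's question was motivated by a problem of Laczkovich \cite{Lac91}: can every set of positive measure in $\R^d$ be mapped onto a cube by a Lipschitz map? Preiss proved that this is possible for $d=2$ (see \cite{Mat97,ACP05}), and we know of no earlier solution for $d\ge3$. The planar proofs in these references collapse Lipschitz tubes. In higher dimensions we collapse the set directly.

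\begin{theorem}\label{thm:ball}
For each $d$ there is $C<\infty$ such that the following hold.
\begin{enumerate}
\item If $A\subset\R^d$, $|A|<\infty$ and $\eps>0$, there is a $1$-Lipschitz map $f\colon\R^d\to\R^d$ with $|f(A)|=0$ and $\|f-\id\|_\infty\le C|A|^{1/d}+\eps$.
\item Every measurable subset of $\R^d$ of positive measure is mapped onto a closed ball of positive radius by some $1$-Lipschitz map of $\R^d$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:points} comes from a Loomis--Whitney inequality for Lipschitz curves in a random direction. An induction on scales would normally lose a constant at each step. We arrange instead that each step gains. If the set has a small isolated cluster, then curves in most directions cannot visit both the cluster and the rest of the set. If it has none, we pass to the cubes where its density first becomes large, and a martingale estimate shows that curves in most directions cannot concentrate on them. This estimate is uniform in the number of scales among the cubes.

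Several of the tools are borrowed. Dilworth's theorem \cite{Dil50} is used as in \cite{ACP05}. The entropy form of Loomis--Whitney inequalities is classical (see \cite{CC09}), and heat flow was brought to multilinear Kakeya problems in \cite{BCT06}. The dichotomy above is in the spirit of concentration--compactness \cite{Lio85}. Our martingale estimate combines the Brownian approach to square functions \cite{GV79} with Kaufman's averaging over directions \cite{Kau68}; martingale and square function ideas also appear in the announcement \cite{CJ}. In Theorem \ref{thm:ball}, Brenier's map is combined with the arithmetic--geometric mean inequality, as in the transport proof of the isoperimetric inequality and in \cite{Ser18}.

\section{Notation and preliminaries}

The implicit constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $d$. Balls are closed, dyadic cubes are half-open, and $\ell(Q)$ is the side length of a cube $Q$. We write $\sigma$ for the uniform probability measure on $S^{d-1}$, and $\pi_e$ for the orthogonal projection onto $e^\perp$.

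Fix $0<\alpha\le1$. Each $e\in S^{d-1}$ defines a partial order on $\R^d$:
\[
x\preceq_e y\quad\Longleftrightarrow\quad |\pi_e(y-x)|\le\alpha\,(y-x)\cdot e .
\]
An \emph{$e$-chain} is a finite totally ordered set. It is \emph{strict} if the inequality is strict whenever $x\preceq_e y$ are distinct points of the chain. An \emph{$e$-curve} is a set $\{se+g(s):s\in\R\}$, where $g\colon\R\to e^\perp$ is $\alpha$-Lipschitz. By linear interpolation, every $e$-chain lies on an $e$-curve.

For a finite set $S$, let $W_e(S)$ be the least number of $e$-chains that cover $S$. By Dilworth's theorem, $S$ contains $W_e(S)$ pairwise incomparable points. Any two of them satisfy $|(y-x)\cdot e|<\alpha^{-1}|\pi_e(y-x)|$. Extending a Lipschitz function, we conclude that
\begin{equation}\label{eq:dilworth}
\text{some $\alpha^{-1}$-graph over $e^\perp$ contains $W_e(S)$ points of $S$.}
\end{equation}

\begin{lemma}\label{lem:product}
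Suppose that $S$ and $T$ are unions of $a$ and $b$ strict $e$-chains, respectively. For all small $\eps>0$, the set $S+\eps T$ has $\#S\cdot\#T$ points and is a union of $ab$ strict $e$-chains.
\end{lemma}

\begin{proof}
Strict inequalities survive small perturbations. Hence, if $S'$ and $T'$ are strict chains, so is $S'+\eps T'$.
\end{proof}

We write $H$ for Shannon entropy, with natural logarithms. Let $\mu$ be a finitely supported probability measure on $\R^d$, and let $X$ have law $\mu$. Given a partition of the support into $e$-chains, let $\Gamma_e$ be the chain containing $X$. For each $e$ we use a partition that maximises $H(X\mid\Gamma_e)$. Taking the first such partition in a fixed list makes this choice measurable in $e$. Define
\[
V(\mu)=\int H(X\mid\Gamma_e)\,d\sigma(e)-\frac1d H(X).
\]
This quantity is invariant under translations and dilations, and it vanishes for point masses. If $Y$ is a function of $X$, put
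\[
\Delta(Y)=\int H(Y\mid\Gamma_e)\,d\sigma(e)-\frac1d H(Y),
\]
and let $\mu_y$ be the law of $X$ given $Y=y$. Since subsets of chains are chains, the chain rule for entropy gives
\begin{equation}\label{eq:chainrule}
V(\mu)\le\Delta(Y)+\sum_y\PP(Y=y)\,V(\mu_y).
\end{equation}
Note that $\Delta(Y)\le\log2$ if $Y$ takes at most two values.

\section{Proof of key result}

The following entropy inequality is our key result.

\begin{theorem}\label{thm:key}
For each $d\ge2$ there is $\alpha>0$ such that $V(\mu)\le\log4$ for every finitely supported probability measure $\mu$ on $\R^d$.
\end{theorem}

By \eqref{eq:chainrule}, the task is to find partitions $Y$ with $\Delta(Y)<0$. This takes three lemmas, the first of which contains the analysis. For a measure $\nu$ on curves, let $\nu[Q]$ be the measure of the set of curves that meet $Q$.

\begin{lemma}\label{lem:martingale}
Let $\QQ$ be a finite nonempty family of disjoint cubes of side at most $1$, whose union $E$ lies in $B(0,2)$. There is a positive measurable function $\Lambda$ on $S^{d-1}$ with
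\begin{equation}\label{eq:average}
\int\Lambda\,d\sigma=O\left(\int_E\int_E|x-y|^{1-d}\,dx\,dy+\alpha^{2/3}|E|\right),
\end{equation}
such that for every $e$, every finitely supported probability measure $\nu$ on $e$-curves, and every $\lambda>0$,
\begin{equation}\label{eq:weak}
\sum_{Q\in\QQ:\ \nu[Q]>\lambda\ell(Q)^{d-1}}|Q|=O\left(\sqrt{\Lambda(e)/\lambda}\right).
\end{equation}
\end{lemma}

\begin{proof}
Write $x=(s,z)$, with $s=x\cdot e$ and $z=\pi_e x$. Put
\[
M=\alpha^{-2/3},\qquad \rho_t=\min(M\sqrt t,1),\qquad \kappa_t=\frac{d}{dt}\rho_t^2 .
\]
Thus $\kappa_t=M^2$ for $t<M^{-2}$ and $\kappa_t=0$ afterwards. Let $G_t$ be the centred Gaussian density with variance $\rho_t^2$ in $s$ and variance $t$ in each coordinate of $z$. It solves
\begin{equation}\label{eq:heat}
\partial_t\phi=\tfrac12(\kappa_t\partial_s^2+\Delta_z)\phi .
\end{equation}
Let $h(\cdot,t)=\mathbf 1_E*G_t$, and define
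\[
\Lambda(e)=\|h(\cdot,1)\|_2^2+\int_0^1\|\nabla_zh(\cdot,t)\|_2^2\,dt+M^{-1}|E| .
\]

\emph{Step 1: the average of $\Lambda$.} By \eqref{eq:heat},
\[
-\frac{d}{dt}\|h\|_2^2=\kappa_t\|\partial_sh\|_2^2+\|\nabla_zh\|_2^2 .
\]
Consequently
\begin{equation}\label{eq:energy}
\int_0^1\kappa_t\|\partial_sh\|_2^2\,dt\le|E|,
\end{equation}
and
\begin{equation}\label{eq:Lambda}
\Lambda(e)=\|h(\cdot,M^{-2})\|_2^2+\int_0^{M^{-2}}\|\nabla_zh\|_2^2\,dt+M^{-1}|E| .
\end{equation}
The first term in \eqref{eq:Lambda} is at most
\[
O(M^{d-1})\int_E\int_E\exp\left(-M^2|\pi_e(x-y)|^2/4\right)dx\,dy .
\]
For a unit vector $\omega$ we have $\sigma\{e:|\pi_e\omega|\le a\}=O(a^{d-1})$. So the average of this term over $e$ is $O(\int_E\int_E|x-y|^{1-d}\,dx\,dy)$. By Plancherel's theorem, the second term is at most
\[
\int|\widehat{\mathbf 1_E}(\xi)|^2\,\frac{|\pi_e\xi|^2}{M^2(\xi\cdot e)^2+|\pi_e\xi|^2}\,d\xi .
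\]
With $\omega=\xi/|\xi|$, the fraction is at most $\min(1,(M\omega\cdot e)^{-2})$. Since $\sigma\{e:|\omega\cdot e|\le a\}=O(a)$, its average is $O(1/M)$. This proves \eqref{eq:average}.

\emph{Step 2: the density of the curves.} From now on $e$ is fixed. Identify each $e$-curve with its function $g$, and set
\begin{align*}
u(x,t)&=\iint G_t\bigl(x-(s',g(s'))\bigr)\,ds'\,d\nu(g),\\
v(x,t)&=\iint G_t\bigl(x-(s',g(s'))\bigr)\,g'(s')\,ds'\,d\nu(g).
\end{align*}
Both functions solve \eqref{eq:heat}, and
\begin{equation}\label{eq:flux}
|v|\le\alpha u,\qquad \partial_su+\operatorname{div}_zv=0,\qquad \int u(s,z,t)\,dz=1 .
\end{equation}
For the middle identity, integrate the $s'$-derivative of $G_t(x-(s',g(s')))$ over $\R$. Let $t_0=\min_{Q\in\QQ}\ell(Q)^2$. On $\R^d\times[t_0,1]$ the functions $h,u,v$ and their spatial derivatives are bounded.

\emph{Step 3: stopping.} Under $\PP_y$, let $(Z_t)_{0\le t\le1}$ be the continuous process run \emph{backwards} from $Z_1=y$, with independent centred Gaussian increments of variance $\kappa_t\,dt$ in $s$ and $dt$ in each coordinate of $z$. By It\^o's formula, if $\phi,\psi$ are among $h$, $u$ and the components of $v$, then $\phi(Z_t,t)$ and $\psi(Z_t,t)$ are martingales as $t$ decreases from $1$ to $t_0$. Their covariation has density
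\[
\kappa_t\,\partial_s\phi\,\partial_s\psi+\nabla_z\phi\cdot\nabla_z\psi .
\]
Let $\mathcal S$ be the event that $u(Z_t,t)\ge\lambda$ for some $t\in[t_0,1]$. Let $\tau$ be the largest such $t$, and put $\tau=t_0$ off $\mathcal S$. Below, integrands are evaluated at $(Z_t,t)$.

Suppose first that $u(y,1)<\lambda$. Then $u(Z_\tau,\tau)\le\lambda$, with equality on $\mathcal S$. Optional stopping gives $\EE_y[u(Z_\tau,\tau)^2]\le\lambda u(y,1)$. Using also $|v|\le\alpha u$, we obtain
\begin{equation}\label{eq:transverse}
\EE_y\int_\tau^1|\nabla_zu|^2dt\le\lambda u(y,1),\qquad
\EE_y\int_\tau^1|\nabla_zv|^2dt\le\alpha^2\lambda u(y,1).
\end{equation}
Since $\partial_su=-\operatorname{div}_zv$ and $\kappa_t\alpha^2\le M^{-1}$, it follows that
\begin{equation}\label{eq:along}
\EE_y\int_\tau^1\kappa_t(\partial_su)^2\,dt=O\bigl(M^{-1}\lambda u(y,1)\bigr).
\end{equation}
By the strong Markov property, $\PP_y(\mathcal S,\,Z_0\in E)=\EE_y[\mathbf 1_{\mathcal S}\,h(Z_\tau,\tau)]$. Therefore
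\begin{align}
\lambda\,\PP_y(\mathcal S,\,Z_0\in E)&\le\EE_y[(hu)(Z_\tau,\tau)]\notag\\
&=(hu)(y,1)+\EE_y\int_\tau^1\bigl(\kappa_t\partial_sh\,\partial_su+\nabla_zh\cdot\nabla_zu\bigr)dt.\label{eq:cov}
\end{align}
Here $(hu)(y,1)\le h(y,1)\sqrt{\lambda u(y,1)}$. If instead $u(y,1)\ge\lambda$, we simply have
\[
\lambda\,\PP_y(\mathcal S,\,Z_0\in E)\le\lambda h(y,1)\le h(y,1)\sqrt{\lambda u(y,1)} .
\]

Now integrate over $y$ in the slab $\Sigma=\{|s|\le4\}$, and apply the Cauchy--Schwarz inequality to each of the three terms in \eqref{eq:cov}. For the factors involving $u$, use \eqref{eq:transverse}, \eqref{eq:along} and $\int_\Sigma u(y,1)\,dy=8$, which follows from \eqref{eq:flux}. For those involving $h$, use \eqref{eq:energy} and the identity $\int\EE_y\phi(Z_t)\,dy=\int\phi$. The three terms are bounded by $O(\sqrt\lambda)$ times
\[
\|h(\cdot,1)\|_2,\qquad (M^{-1}|E|)^{1/2},\qquad \Bigl(\int_0^1\|\nabla_zh\|_2^2\,dt\Bigr)^{1/2},
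\]
respectively. Hence
\begin{equation}\label{eq:hit}
\int_\Sigma\PP_y(\mathcal S,\,Z_0\in E)\,dy=O\left(\sqrt{\Lambda(e)/\lambda}\right).
\end{equation}

\emph{Step 4: cubes met by many curves stop the process.} By translation invariance of Lebesgue measure, the left side of \eqref{eq:hit} equals
\[
\int_E\PP^x(\mathcal S,\,Z_1\in\Sigma)\,dx,
\]
where under $\PP^x$ the process has the same increments but starts from $Z_0=x$.

Let $x\in Q\in\QQ$, and write $\ell=\ell(Q)$ and $\rho=\rho_{\ell^2}$. Then $\ell\le\rho\le1$ and $\alpha\rho\le\alpha M\ell\le\ell$. With $\PP^x$-probability $\Omega(1)$,
\[
|(Z_{\ell^2}-x)\cdot e|\le\rho,\qquad|\pi_e(Z_{\ell^2}-x)|\le\ell,\qquad|(Z_1-Z_{\ell^2})\cdot e|\le1 .
\]
On this event $Z_1\in\Sigma$. If a curve $g$ meets $Q$ at $(s_0,g(s_0))$, then $|g(s')-g(s_0)|\le\ell$ for $|s'-s_0|\le\rho$. For these $s'$ we get
\[
G_{\ell^2}\bigl(Z_{\ell^2}-(s',g(s'))\bigr)=\Omega(\rho^{-1}\ell^{1-d}).
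\]
Thus $u(Z_{\ell^2},\ell^2)\ge c_0\,\nu[Q]\,\ell^{1-d}$, where $c_0>0$ depends only on $d$. So each cube with $\nu[Q]>c_0^{-1}\lambda\ell^{d-1}$ contributes $\Omega(|Q|)$ to the left side of \eqref{eq:hit}. Replacing $\lambda$ by $c_0\lambda$ gives \eqref{eq:weak}.
\end{proof}

The next lemma turns this estimate into a gain for measures with no small heavy cluster.

\begin{lemma}\label{lem:spread}
There is $\eta=\eta(d)\in(0,1/2)$ such that, for each $r\in(0,1)$, the following holds when $\alpha$ is small enough in terms of $d$ and $r$. If $\mu$ is supported in $B(0,1)$ and gives mass at most $2\eta$ to every ball of radius $r$, then $\Delta(Y)\le-2$ for some function $Y$ of $X$.
\end{lemma}

\begin{proof}
Take $K$ so large that $\sqrt d\,K^{-1/d}\le r/2$. Let $\QQ$ consist of the maximal dyadic cubes with $\mu(Q)>K|Q|$, and let $E$ be their union. Since $\mu$ is finitely supported, $\QQ$ is finite and covers the support. The cubes have diameter at most $r/2$, and
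\begin{equation}\label{eq:CZ}
K|Q|<\mu(Q)\le2^dK|Q|\qquad(Q\in\QQ).
\end{equation}
It follows that $E\subset B(0,2)$, that $|E|\le1/K$, and that $|E\cap B(x,r/2)|\le2\eta/K$ for all $x$. The integral of $|y|^{1-d}$ over a set of measure $m$ is $O(m^{1/d})$. Therefore
\begin{equation}\label{eq:potential}
\sup_x\int_E|x-y|^{1-d}\,dy=O\left((\eta/K)^{1/d}+r^{1-d}/K\right).
\end{equation}

Let $Y$ be the cube containing $X$. Extend each chain of the partition for $e$ to an $e$-curve, and let $\nu_e$ be the law of the curve that extends $\Gamma_e$. Given $Y=Q$, the chain $\Gamma_e$ belongs to a family of chains whose unconditional probability is at most $\nu_e[Q]$. So the relative entropy of its conditional law with respect to its unconditional law is at least $-\log\nu_e[Q]$. Averaging over $Q$,
\[
H(Y)-H(Y\mid\Gamma_e)\ge-\EE\log\nu_e[Y].
\]
Also $H(Y)\le-\EE\log(K\ell(Y)^d)$ by \eqref{eq:CZ}. With $a_e=\nu_e[Y]\,\ell(Y)^{1-d}$, these two bounds give
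\begin{equation}\label{eq:increment}
H(Y\mid\Gamma_e)-\frac1dH(Y)\le\EE\log a_e-\frac{d-1}{d}\log K .
\end{equation}

By \eqref{eq:weak} and \eqref{eq:CZ}, we have $\PP(a_e>\lambda)\le(\lambda_e/\lambda)^{1/2}$ for all $\lambda>0$, where $\lambda_e=O(K^2\Lambda(e))$. Hence $\EE\log a_e\le\log\lambda_e+2$. We integrate \eqref{eq:increment} over $e$, using Jensen's inequality, \eqref{eq:average} and \eqref{eq:potential}. The result is
\[
\exp\Delta(Y)=O\left(K^{1+1/d}\int\Lambda\,d\sigma\right)
=O\left(\eta^{1/d}+r^{1-d}K^{1/d-1}+\alpha^{2/3}K^{1/d}\right).
\]
Choose $\eta$ in terms of $d$, then $K$ in terms of $d$ and $r$, and finally $\alpha$, so that the right side is at most $\exp(-2)$.
\end{proof}

A small heavy cluster gives a gain for a more elementary reason.

\begin{lemma}\label{lem:cluster}
For each $\eta\in(0,1/2)$ there are $r\in(0,1)$ and $c>0$ such that the following holds when $\alpha$ is small enough in terms of $d$ and $\eta$. Suppose that $\mu$ gives mass less than $1/2$ to every ball of radius $1/2$, and mass at least $\eta$ to some ball $B(x_0,r)$. Then $\Delta(Y)\le-c$ for some function $Y$ of $X$.
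\end{lemma}

\begin{proof}
Let $D$ be a large integer, let $r=D^{-D}/2$, and assume $\alpha\le1/D$. Put $B_j=B(x_0,D^jr)$. There is $0\le j<D$ with $\mu(B_{j+1}\setminus B_j)\le1/D$. Let $Y=\mathbf 1_{B_j}(X)$. Since $\eta\le\mu(B_j)<1/2$, we have $H(Y)\ge b(\eta)$, where $b$ is the binary entropy function.

We predict $Y$ from $\Gamma_e$ by guessing that $Y=1$ exactly when $\Gamma_e$ meets $B_j$. The guess is correct if $X\in B_j$. If $X\notin B_{j+1}$ and the guess is wrong, then $X$ is comparable with some $x\in B_j$, and so
\[
|\pi_e(X-x_0)|\le\alpha|X-x|+|x-x_0|\le\frac3D\,|X-x_0| .
\]
For fixed $X$, this holds on a set of directions of measure $O(1/D)$. The probability of error, averaged over $e$, is thus $O(1/D)$. By Fano's inequality and the concavity of $b$,
\[
\int H(Y\mid\Gamma_e)\,d\sigma(e)\le b(O(1/D))\le\frac{b(\eta)}{2d}
\]
if $D$ is large enough. We may take $c=b(\eta)/(2d)$.
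\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Take $\eta$ from Lemma \ref{lem:spread}, then $r$ and $c$ from Lemma \ref{lem:cluster}, and then $\alpha$ small enough for both lemmas. Fix $N$, and let $V^*$ be the supremum of $V$ over measures with at most $N$ atoms. Then $0\le V^*\le\log N$. Let $\mu$ be such a measure.

If $\mu$ has an atom of mass at least $1/2$, apply \eqref{eq:chainrule} to the indicator of that atom. This gives $V(\mu)\le\log2+V^*/2$.

Otherwise, a smallest ball $B$ with $\mu(B)\ge1/2$ has positive radius, and we may assume that $B=B(0,1)$. Every smaller ball has mass less than $1/2$. If some ball of radius $r$ has mass at least $\eta$, then $V(\mu)\le V^*-c$ by Lemma \ref{lem:cluster} and \eqref{eq:chainrule}.

In the remaining case, Lemma \ref{lem:spread} applies to the normalised restriction $\mu'$ of $\mu$ to $B$, so $V(\mu')\le V^*-2$. Applying \eqref{eq:chainrule} to the indicator of $B$, we get
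\[
V(\mu)\le\log2+V^*-2\mu(B)\le V^*-(1-\log2).
\]

Taking the supremum over $\mu$, we have shown that
\[
V^*\le\max\bigl\{\log2+V^*/2,\ V^*-c,\ V^*-(1-\log2)\bigr\}.
\]
As $V^*$ is finite, this forces $V^*\le\log4$. The bound does not depend on $N$.
\end{proof}

\section{Proofs of Theorems \ref{thm:tubes} and \ref{thm:points}}

\begin{proof}[Proof of Theorem \ref{thm:points}]
Let $\alpha$ be as in Theorem \ref{thm:key}. For a finite nonempty set $S$, put
\[
\delta(S)=\frac{d-1}{d}\log\#S-\int\log W_e(S)\,d\sigma(e).
\]
If $\mu$ is uniform on $S$, then $H(X\mid\Gamma_e)\ge\log\#S-\log W_e(S)$. Hence $\delta(S)\le V(\mu)\le\log4$.

The constant can be removed by taking products. For almost every $e$, all $e$-chains in $S$ are strict, and then $W_e(S+\eps S)\le W_e(S)^2$ for small $\eps$ by Lemma \ref{lem:product}. Fatou's lemma gives $\liminf_{\eps\downarrow0}\delta(S+\eps S)\ge2\delta(S)$. Since $\sup_S\delta(S)$ is finite, it must be at most $0$. That is,
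\begin{equation}\label{eq:LW}
\int\log W_e(S)\,d\sigma(e)\ge\frac{d-1}{d}\log\#S .
\end{equation}
Together with \eqref{eq:dilworth}, this proves the first assertion for $k=d-1$.

For smaller $k$ we use downward induction. Write $P_U$ for the orthogonal projection onto a subspace $U$. Suppose that $\dim U=k+1$, and that $T\subset S$ has at least $n^{(k+1)/d}$ points, with $|x-y|=O(|P_U(x-y)|)$ on $T$. Apply the hypersurface case in $U$ to $P_U(T)$. We obtain a $k$-dimensional subspace $U'\subset U$ and a set $T'\subset T$ with
\[
\#T'\ge(\#T)^{k/(k+1)}\ge n^{k/d},\qquad |x-y|=O(|P_{U'}(x-y)|)\ \text{ on }T'.
\]
By Kirszbraun's theorem, $T'$ lies on an $O(1)$-graph over $U'$.

To cover $S$, remove such subsets one at a time. For $m\ge1$, concavity gives
\[
(m-m^{k/d})^{1-k/d}\le m^{1-k/d}-(1-k/d).
\]
So the process ends after at most $\frac{d}{d-k}\,n^{1-k/d}$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tubes}]
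Let $F$ be a finite union of closures of dyadic cubes. Subdivide it into $n$ cubes of a common side $\ell$, and cover their centres by at most $d\,n^{1-k/d}$ graphs using Theorem \ref{thm:points}. The tubes of width $\sqrt d\,\ell$ around these graphs cover $F$, and
\[
\sum_jw(T_j)^{d-k}=O\bigl((n\ell^d)^{1-k/d}\bigr)=O\bigl(|F|^{1-k/d}\bigr).
\]
Now let $|A|<\infty$ and $\eps'>0$. Decomposing a suitable open neighbourhood of $A$ into dyadic cubes, we find sets $F_j$ of the above kind with
\begin{equation}\label{eq:exhaust}
A\subset\bigcup_{j\ge0}F_j,\qquad|F_0|\le|A|+\eps',\qquad|F_j|\le2^{-j}\eps'\quad(j\ge1).
\end{equation}
Summing over $j$ and taking $\eps'$ small proves the estimate.

In particular, Lebesgue null sets are $\LL_k(L)$-tube null. Conversely, by Fubini's theorem, a tube of width $w$ meets a ball of radius $R$ in measure $O(R^kw^{d-k})$. So tube null sets are Lebesgue null. The same bound shows that the estimate is sharp for balls.
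\end{proof}

\section{Proof of Theorem \ref{thm:coordinates}}

In this section $\alpha=1/L$, and $e_1,\dots,e_d$ is the standard basis. An $L$-graph over $e_i^\perp$ contains at most one point of a strict $e_i$-chain. We first build one set which beats the Loomis--Whitney bound by a small factor. It consists of two horizontal lattices, rotated slightly in opposite senses. A chain that drifts out of one layer can continue in the other.

\begin{lemma}\label{lem:example}
There is a finite set $S\subset\R^3$ which, for $i=1,2,3$, is a union of $N_i$ strict $e_i$-chains, where $N_1N_2N_3<(\#S)^2$.
\end{lemma}

\begin{proof}
Fix an integer $q>2/\alpha$, and put $\theta=1/q$ and $h=q/\alpha$. The lattices
\[
\Lambda_\pm=\{(x,y):\ y\mp\theta x\in\Z,\ x\pm\theta y\in\Z\}
\]
have density $1+\theta^2$ and contain $q\Z^2$. So each has exactly $q^2+1$ points in every half-open cell of $q\Z^2$. For a large multiple $N$ of $q$, let
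\[
S_\pm=(\Lambda_\pm\cap[0,N)^2)\times\{\pm h\},\qquad S=S_+\cup S_- .
\]
Each layer has $m=(1+\theta^2)N^2$ points. Match the two layers within each cell. Since $\sqrt2\,q<2h\alpha$, the pairs are strict $e_3$-chains, and we may take $N_3=m$.

Let $R_j^\pm$ be the part of $S_\pm$ on the line $y=j\pm\theta x$. These rows are strict $e_1$-chains. The set $S$ is covered by the rows $R_j^+$ with $-\theta N<j<N$ and the rows $R_j^-$ with $0\le j<(1+\theta)N$. There are at most $2(1+\theta)N$ of them.

Fix an integer $D\ge2h$, and let $1\le i<\theta N-D$. The row $R^+_{N-i}$ lies in $\{x\le qi\}$, on a line that meets $y=N$ at $x=qi$. The row $R^-_{N+i+D}$ lies in $\{x\ge q(i+D)\}$, on a line that meets $y=N$ at $x=q(i+D)$. For points $(x,y,h)$ and $(x',y',-h)$ of these two rows, we therefore have
\[
|y'-y|\le\theta(x'-x),\qquad 2h\le D\le\theta(x'-x).
\]
As $\sqrt2\,\theta<\alpha$, the union of the two rows is a strict $e_1$-chain. The same argument at the edge $y=0$ joins $R_i^-$ to $R^+_{-i-D}$. No row is used twice in these $2(\theta N-D-1)$ unions, so we may take $N_1=2N+2D+2$.

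The map $(x,y,z)\mapsto(y,x,-z)$ preserves $S$, so we may take $N_2=N_1$. Finally,
\[
\frac{N_1N_2N_3}{(\#S)^2}=\frac{(N+D+1)^2}{(1+\theta^2)N^2},
\]
which is less than $1$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coordinates}]
Regard the set $S$ of Lemma \ref{lem:example} as a subset of $\R^d$. For $i>3$, cover it by $N_i=\#S$ singletons. Then $N_1\cdots N_d<(\#S)^{d-1}$.

Use Lemma \ref{lem:product} to form the product $S'$ of the $d$ sets obtained from $S$ by permuting the coordinates cyclically. It has $(\#S)^d$ points. For every $i$, it is a union of $N_1\cdots N_d$ strict $e_i$-chains, and this number equals $(\#S')^{1-1/d-c}$ for some $c>0$. Repeated products of $S'$ with itself have the same property with the same $c$. These are the required sets.
\end{proof}

\section{Proof of Theorem \ref{thm:ball}}

We use the following theorem of Brenier \cite{Bre91} and McCann \cite{McC97}. If $U\subset\R^d$ is bounded and open and $|U|=|B(0,R)|>0$, then there is a convex function $\Psi$ such that
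\begin{equation}\label{eq:MA}
|\nabla\Psi|\le R\quad\text{and}\quad\det D^2\Psi=1\qquad\text{almost everywhere on }U.
\end{equation}
Here $D^2\Psi$ is the absolutely continuous part of the distributional Hessian. We may take $\Psi$ to be $R$-Lipschitz on all of $\R^d$, by passing to the supremum of its affine minorants with slope in $B(0,R)$.

Put $C_0=2|B(0,1)|^{-1/d}$. Call a $1$-Lipschitz map $g\colon\R^d\to\R^d$ \emph{admissible} for a compact set $F$ if
\[
\|g-\id\|_\infty\le C_0\bigl(|F|^{1/d}-|g(F)|^{1/d}\bigr).
\]
The difference in brackets is the \emph{gain} of $g$. The identity is admissible. If $g$ is admissible for $F$ and $g'$ is admissible for $g(F)$, then $g'\circ g$ is admissible for $F$.

\begin{lemma}\label{lem:step}
If $|F|>0$, some map admissible for $F$ has positive gain.
\end{lemma}

\begin{proof}
Choose a bounded open set $U\supset F$ with $|U|\le2^d|F|$. Let $\Psi$ and $R$ be as above, so that $R\le C_0|F|^{1/d}$. The singular part of the Hessian of $\Psi$ is positive semidefinite. Hence \eqref{eq:MA} and the arithmetic--geometric mean inequality give $\Delta\Psi\ge d$ on $U$, in the sense of distributions.

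After mollifying at a small scale, we may assume that $\Psi$ is smooth, convex and $R$-Lipschitz, with bounded Hessian and with $\Delta\Psi\ge d$ on $F$. For small $t>0$, the derivative of $g=\id-t\nabla\Psi$ is symmetric, with eigenvalues in $[0,1]$. So $g$ is $1$-Lipschitz, and on $F$ we have
\[
\det Dg\le\left(\frac{\operatorname{tr}Dg}{d}\right)^d\le(1-t)^d .
\]
Thus the gain is at least $t|F|^{1/d}$, while $\|g-\id\|_\infty\le tR\le C_0t|F|^{1/d}$.
\end{proof}

We have no control on the size of $t$. The greedy argument of Br\'ezis and Browder \cite{BB76} gets around this.

\begin{lemma}\label{lem:collapse}
Every compact set $F$ has an admissible map $f$ with $|f(F)|=0$.
\end{lemma}

\begin{proof}
Let $F^0=F$. Given $F^n$, let $s_n$ be the supremum of the gains of its admissible maps. Choose an admissible $g_n$ with gain at least $s_n/2$, and put $F^{n+1}=g_n(F^n)$. The gains are summable, so $s_n\to0$. For the same reason, the limits
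\[
f_n=\lim_{m\to\infty}g_m\circ\dots\circ g_n
\]
exist uniformly. They are $1$-Lipschitz, and the compact set $F^\infty=f_n(F^n)$ does not depend on $n$. A $1$-Lipschitz map does not increase measure, so $|F^\infty|\le|F^m|$ for all $m$. It follows that $f_n$ is admissible for $F^n$.

If $|F^\infty|>0$, Lemma \ref{lem:step} gives a map $g$ admissible for $F^\infty$, with gain $s>0$. Then $g\circ f_n$ is admissible for $F^n$, and so $s_n\ge s$ for all $n$. This is a contradiction, and we may take $f=f_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
For (1), take compact sets $F_j$ as in \eqref{eq:exhaust}. Apply Lemma \ref{lem:collapse} to $F_0$, then to the image of $F_1$ under the map obtained so far, and so on. The $j$-th map moves points by at most $C_0|F_j|^{1/d}$. Hence the compositions converge uniformly to a $1$-Lipschitz map $f$, which satisfies the required bound if $\eps'$ is small. Each $f(F_j)$ is a $1$-Lipschitz image of a null set, so $|f(A)|=0$.

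For (2), let $E$ be a compact subset of positive measure of the given set. By Lebesgue's density theorem, there are balls $B=B(x_0,R)$ with $|B\setminus E|/|B|$ as small as we like. By (1), we can choose such a ball and a $1$-Lipschitz map $f$ with
\[
|f(B\setminus E)|=0,\qquad\|f-\id\|_\infty\le R/2 .
\]
Let $y\in B'=B(x_0,R/2)$. The map $x\mapsto y+x-f(x)$ sends $B$ into itself, so Brouwer's theorem gives $y\in f(B)$. Therefore $f(E)$ contains almost every point of $B'$. Being compact, it contains all of $B'$. Composing $f$ with the nearest point projection onto $B'$ finishes the proof.
\end{proof}

\section{Generalizations}\label{sec:gen}

We close with two further consequences of \eqref{eq:LW} and some questions.

Averaging over orthonormal bases shows that every finite set $S$ admits one, say $e_1,\dots,e_d$, with
\[
\prod_{i=1}^dW_{e_i}(S)\ge(\#S)^{d-1}.
\]
So the Loomis--Whitney inequality survives, with constant $1$, when lines are replaced by Lipschitz curves, provided the axes are chosen after the set. By Lemma \ref{lem:example}, the proviso is needed for $d\ge3$.

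Next we derive the decomposition of null sets announced in \cite{CJ}. Let $e_1,\dots,e_m$ now be an $(\alpha/10)$-dense subset of $S^{d-1}$, and let $\mathcal C_i$ be the family of $(\alpha/10)$-graphs over the line $\R e_i$. For $k=d-1$, the tubes in the proof of Theorem \ref{thm:tubes} surround $\alpha^{-1}$-graphs over hyperplanes $e^\perp$. Assign to each tube an index $i$ with $|e-e_i|\le\alpha/10$. A curve in $\mathcal C_i$ is an $(\alpha/2)$-graph over $\R e$, so it meets the tube in length $O(w)$, where $w$ is the width.

Given a null set $A$ and $j\ge1$, take a cover of total width at most $2^{-j}$, and let $U_{i,j}$ be the union of its tubes of index $i$. The $m$ sets
\[
A_i=A\cap\limsup_{j\to\infty}U_{i,j}
\]
cover $A$. For every $J$, the set $A_i$ lies in the open set $\bigcup_{j\ge J}U_{i,j}$, which meets each curve of $\mathcal C_i$ in length $O(2^{-J})$.

The constant $L$ given by our proof is computable but very large, and we do not know its optimal value for any $d\ge3$. Passing to a net, as above, shows that finitely many fixed directions suffice in Theorem \ref{thm:points}, at the cost of increasing $L$. We do not know how many are needed. Finally, our arguments use the full flexibility of Lipschitz graphs. They do not address the problem, raised in \cite{SS15}, of finding the exact gauge functions for tubes around lines.

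\end{document}
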